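\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Coulomb gas on a curve with corners]{Corner asymptotics for the Coulomb gas on a Jordan curve at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded factor, the partition function of $n$ logarithmic charges at any inverse temperature $\beta>0$ on a piecewise analytic Jordan curve without cusps. Relative to the circle it grows like an explicit power of $n$ that depends only on $\beta$ and the angles. This proves a conjecture of Johansson and Viklund, with error $O(1)$ in place of the conjectured $o(\log n)$. We obtain the corresponding formula for Fekete points. The proof represents the energy as a contour integral of a meromorphic kernel and moves the contour until only the corners contribute. We also disprove two companion conjectures on Weil--Petersson curves, one for $\beta>4$ and one for Fekete points.
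\end{abstract}

\keywords{Coulomb gas; orthogonal polynomials; integral representation; corners; Fekete points; Loewner energy; conformal map.}

\maketitle

\section{Introduction}

Let $L$ be a rectifiable Jordan curve of logarithmic capacity one, and let $\beta>0$. The partition function of the Coulomb gas on $L$ and its normalized version are
\[
Z_n(L)=\frac1{n!}\int_{L^n}\prod_{j<k}|\zeta_j-\zeta_k|^\beta\prod_{j=1}^n|d\zeta_j|,
\qquad \cZ_n=\frac{Z_n(L)}{Z_n(\T)},
\]
where $\T$ is the unit circle. Other capacities are reached by scaling. For $\beta=2$, $Z_n(L)$ is the Gram determinant that governs the Szeg\H{o} polynomials of $L$. Its counterpart for $\beta=\infty$ is the discriminant of the Fekete points,
\[
\Delta_n(L)=\max_{\zeta_1,\dots,\zeta_n\in L}\prod_{j\ne k}|\zeta_j-\zeta_k|.
\]

For smooth curves these quantities are well understood. Pommerenke \cite{Pom} proved that $\Delta_n(L)/n^n$ converges when $L$ is analytic. The limit of $\cZ_n$ was found by Johansson \cite{Joh} for $\beta=2$. For general $\beta$ it was predicted by Wiegmann and Zabrodin \cite{WZ} and established by Courteaut and Johansson \cite{CJ}. Smooth arcs and external fields are treated in \cite{CJV} and \cite{JW}.

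The limit involves two conformal energies of $L$, and a single corner makes both infinite. Johansson and Viklund \cite{JV} found the resulting logarithmic divergence for a different model, the determinantal ($\beta=2$) gas that fills the interior of $L$. For the gas on the curve itself they conjectured \cite[Conjecture 1.11]{JV} that, if $L$ is piecewise analytic with exterior angles $\gamma_1\pi,\dots,\gamma_m\pi$, then for every $\beta$
\begin{equation}\label{conj}
\lim_{n\to\infty}\frac{\log\cZ_n}{\log n}=\chi_\beta:=
\sum_{p=1}^m(1-\gamma_p)^2\left[\frac1{12(2-\gamma_p)}+\frac{(\beta-2)^2}{8\beta\gamma_p}\right].
\end{equation}
We have found no proof of this in the literature for any value of $\beta$. The purpose of this paper is to prove the stronger statement
\[
\log\cZ_n=\chi_\beta\log n+O(1)\qquad\text{for every }\beta>0.
\]
This is Theorem \ref{main} in Subsection \ref{ss:formulas}. Subsection \ref{ss:fekete} gives the analogue for Fekete points. Subsection \ref{ss:special} gives a curve that refutes two other conjectures of \cite{JV}. Section \ref{proofs} contains the proofs.

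One step, the deformation of a contour, follows Mi\~na-D\'{\i}az's work on Carleman polynomials \cite{MD}. He represents the $n$th polynomial by the integral of an $n$th power against the kernel $\varphi'(u)\varphi'(v)/(\varphi(u)-\varphi(v))^2$ of a conformal map $\varphi$. He then uses Schwarz reflection to push the contour into the region where the power is small. The contour stays attached only at the corners, where Lehman's expansion applies.

We write the energy of a configuration as an integral of the same kernel, formed with the exterior map, against the logarithm of a characteristic polynomial $X$. This polynomial factors as $X=Y\cdot(1-B)$, where $Y$ is a reversed orthogonal polynomial on the circle and $B$ is a Blaschke product of degree $n$. Here $B$ takes the place of the $n$th power. Moving the contour shows that the factor $1-B$ is felt only at distance of order $1/n$ from the corners. The remaining term $\log Y$ is dominated by a Gaussian field, with the sharp constant, for every $\beta$.

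Several other ingredients are borrowed. The transfer to the circle through the Grunsky coefficients and the use of level curves are from \cite{Joh,CJ}. The law of $Y$ comes from Killip and Nenciu \cite{KN}; see also \cite{KK}. The replacement of $X$ by $Y$ was used for another purpose in \cite{CMN}, and the Gaussian limit of the martingale $\log Y$ is due to Chhaibi and Najnudel \cite{CN}. Our lower bound uses Jack polynomials in the manner of Jiang and Matsumoto \cite{JM}. For $\beta\le2$, Gorbunov \cite{Gor} has used them to obtain a Gaussian bound for $\log X$ itself.

\section{Main results}

\subsection{Asymptotic formulas}\label{ss:formulas}

Let $\D$ be the unit disk. Let $G$ and $\Omega$ be the interior and the exterior of $L$; we may assume $0\in G$. Let $\psi(w)=w+O(1)$ map $|w|>1$ conformally onto $\Omega$, and put $\phi=\psi^{-1}$. For $t\ge0$, let $L_t$ be the image of $|w|=e^t$, with interior $G_t$ and exterior $\Omega_t$. Let $\varphi_t:G_t\to\D$ be conformal with $\varphi_t(0)=0$.

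Write $\cD_U(v)=\pi^{-1}\int_U|\nabla v|^2dA$, and $\cD_U(v,v')$ for the associated bilinear form. When $L_t$ is smooth, its Loewner and Fekete--Pommerenke energies are
\begin{align*}
I^L(L_t)&=\cD_{\Omega_t}(\log|\phi'|)+\cD_{G_t}(\log|\varphi_t'|)-4\log|\varphi_t'(0)|-4t,\\
I^F(L_t)&=\cD_{\Omega_t}(\log|\phi'|)+\cD_{G_t}(v),
\end{align*}
where $v$ is harmonic in $G_t$ and equals $\log|\phi'|$ on $L_t$. We quote the smooth case for comparison only.

\begin{thm}[Courteaut and Johansson \cite{CJ}]\label{smooth}
If $L$ is of class $C^{13}$, then
\[
\lim_{n\to\infty}\log\cZ_n=\frac1{24}I^L(L)+\frac{(\beta-2)^2}{16\beta}I^F(L).
\]
\end{thm}

We now set up the integral representation. For $|u|,|v|>1$ put
\[
K(u,v)=\log\frac{\psi(u)-\psi(v)}{u-v}=-\sum_{k,l\ge1}a_{kl}u^{-k}v^{-l},
\]
\[
\cL(u,v)=\partial_u\partial_vK(u,v)=\frac{\psi'(u)\psi'(v)}{(\psi(u)-\psi(v))^2}-\frac1{(u-v)^2}.
\]
Let $\cA$ be the space of analytic functions in $\D$ that vanish at $0$. For $f\in\cA$ write
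\[
f(z)=-\sum_{k\ge1}\frac{s_k(f)}kz^k,\qquad f_t(z)=f(e^{-t}z),\qquad
\|f\|^2=\frac1\pi\int_\D|f'|^2dA=\sum_{k\ge1}\frac{|s_k(f)|^2}k.
\]
If $f,g\in\cA$ are analytic on $\overline\D$, define
\begin{align*}
q(f,g)&=\frac1{(2\pi i)^2}\oint\!\!\oint\cL(u,v)f(u)g(v)\,du\,dv=-\sum_{k,l}a_{kl}s_k(f)s_l(g),\\
\ell(f)&=-\frac1{2\pi i}\oint f'(u)\log\psi'(u)\,du=-\sum_{k,l}a_{kl}s_{k+l}(f),\\
S(f)&=\re\Big[\frac\beta2q(f,f)+\Big(1-\frac\beta2\Big)\ell(f)\Big].
\end{align*}
The integrals are over a circle of radius slightly larger than one. If $f=\sum_jc_j\log(1-z/v_j)$ with $|v_j|>1$, then
\begin{equation}\label{charges}
q(f,f)=\sum_{j,k}c_jc_kK(v_j,v_k),\qquad \ell(f)=\sum_jc_j\log\psi'(v_j).
\end{equation}

Given distinct $w_1,\dots,w_n\in\T$ and weights $\mu_j>0$ of sum one, put
\[
X(z)=\prod_{j=1}^n(1-z\bar w_j),\qquad Y(z)=X(z)\sum_{j=1}^n\frac{\mu_j}{1-z\bar w_j}.
\]
The last sum has real part greater than $1/2$ in $\D$, so $\log X$ and $\log Y$ belong to $\cA$. For $f=\log X$ we define $q(f,f)$, $\ell(f)$ and $S(f)$ as the limits of their values at $f_t$ as $t\to0$. These limits exist for almost every configuration.

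Unless we say otherwise, $(w_j)$ follows the circular $\beta$-ensemble, with density proportional to $\prod_{j<k}|w_j-w_k|^\beta$. The weights are independent of $(w_j)$, with density proportional to $\prod_j\mu_j^{\beta/2-1}$. We write $\E_\mu$ for the average over the weights alone. The substitution $\zeta_j=\psi(w_j)$ and \eqref{charges} give
\begin{equation}\label{rep}
\cZ_n=\E\,e^{S(\log X)}.
\end{equation}

The curves of the conjecture are those that satisfy the following conditions.
\begin{enumerate}
\item[\textbf{A.1:}] The Jordan curve $L$ consists of $m\ge1$ arcs that meet at the corners $z_p=\psi(\omega_p)$, $1\le p\le m$. Each arc is the image of $[0,1]$ under a function that is analytic, with nonzero derivative, on a neighborhood of $[0,1]$.
\item[\textbf{A.2:}] The exterior angle at $z_p$ is $\gamma_p\pi$, where $0<\gamma_p<2$ and $\gamma_p\ne1$.
\end{enumerate}
Put $d(w)=\min_p|w-\omega_p|$, $\rho=\min(1,\gamma_1,\dots,\gamma_m)$ and $\kappa=\rho/4$. For small $c>0$, the region
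\[
\Gamma_c=\{re^{i\theta}:0\le r<1-c\,d(e^{i\theta})\}
\]
approaches $\T$ only at the points $\omega_p$, and does so nontangentially. The constant $c=c(L)$ is fixed in Lemma \ref{kernel}. Define
\[
V(x)=\max\Big(nx,\frac1{nx}\Big),\qquad
N(f)^2=\int_{\Gamma_{c/2}}|f'(z)|^2\,V(1-|z|)^{-2\kappa}\,dA(z).
\]
Thus $N(f)^2$ measures the part of the Dirichlet integral of $f$ that lies at distance about $1/n$ from the $\omega_p$. The next theorem says that this part alone controls the effect of replacing $X$ by $Y$.

\begin{thm}\label{compare}
Assume A.1 and A.2, and let $\delta,\varepsilon\in(0,1)$. There are $\tau\in(0,1)$ and $C$ such that the following holds for all large $n$. Let $w_1,\dots,w_n\in\T$ be distinct points with $d(w_j)\ge\delta/n$. Put $f=\log X$, $g=\log Y$ and $t=\tau/n$. Then
\[
\E_\mu\big|q(f,f)-q(g_t,g_t)\big|+\E_\mu\big|\ell(f)-\ell(g_t)\big|+\sum_{j=1}^n\frac1{(1+nd(w_j))^2}
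\le\varepsilon\,\E_\mu N(g)^2+C.
\]
The same holds for the nonrandom weights $\mu_j=1/n$.
\end{thm}

From this we derive our main result.

\begin{thm}\label{main}
Assume A.1 and A.2, and let $\beta>0$. There is $C=C(L,\beta)$ such that
\[
C^{-1}n^{\chi_\beta}\le\cZ_n\le Cn^{\chi_\beta},\qquad n\ge1.
\]
In particular, \eqref{conj} holds.
\end{thm}

Theorem \ref{smooth} therefore survives, up to a bounded error, if the energies are taken on the level curve $L_{1/n}$.

\begin{cor}\label{cor}
Under the same assumptions,
\[
\log\cZ_n=\frac1{24}I^L(L_{1/n})+\frac{(\beta-2)^2}{16\beta}I^F(L_{1/n})+O(1).
\]
\end{cor}

We do not prove that the $O(1)$ term converges.

\subsection{Fekete points}\label{ss:fekete}

\begin{thm}\label{fekete}
Assume A.1 and A.2. Then
\[
\log\Delta_n(L)=n\log n+\chi_*\log n+O(1),\qquad
\chi_*:=\sum_{p=1}^m\frac{(1-\gamma_p)^2}{4\gamma_p}.
\]
\end{thm}

For the square of capacity one, for example, $\Delta_n(L)$ is comparable to $n^{n+1/6}$, and $\chi_\beta=\frac16+\frac{(\beta-2)^2}{12\beta}$.

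\subsection{The case of a special Weil--Petersson curve}\label{ss:special}

A quasicircle is called a Weil--Petersson curve if $\psi''/\psi'$ is square integrable over $|w|>1$. This is equivalent to finite Loewner energy \cite{TT,Wang}. For $\beta=2$, these are exactly the curves for which $\cZ_n$ stays bounded \cite{Joh}. Conjectures 1.10 and 1.12 of \cite{JV} assert the same for every $\beta$ and for $\Delta_n(L)/n^n$. Both are false.

\begin{thm}\label{wp}
The formula
\[
\log\psi'(w)=\frac1{10}\sum_{j\ge1}j^{-2}\,2^{-j}\,w^{-4^j}
\]
defines a Weil--Petersson curve $L$ of class $C^1$ and capacity one. For every $\beta>0$ and $n=4^j$,
\[
\cZ_n\ge\frac{n^{1-4/\beta}}{C(\beta)\,j^4},\qquad
\log\frac{\Delta_n(L)}{n^n}\ge\frac{\sqrt n}{20j^2}.
\]
Hence $\Delta_n(L)/n^n$ is unbounded, and so is $\cZ_n$ for every $\beta>4$.
\end{thm}

The example says nothing about the first conjecture when $\beta\le4$.

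\section{Proofs}\label{proofs}

We put $\alpha=2/\beta$. Constants $C$ may depend on $L$ and $\beta$, but not on $n$ or $t$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$. Under A.1 and A.2 it is enough to consider large $n$ and small $t>0$, and we do so.

\subsection{Orthogonal polynomials and the circular ensemble}

Let $\Xi\in\cA$ be the random function whose coefficients $s_k(\Xi)$ are independent, rotation invariant complex Gaussians with $\E|s_k(\Xi)|^2=\alpha k$. By a \emph{polynomial functional} we mean a polynomial in $s_1,s_2,\dots$, without complex conjugates. We give $s_k$ the weight $k$. We use four known facts.

\smallskip
\noindent\textbf{(F1)} (\cite[VI.10]{Mac}, \cite[Section 4.1 and Theorem 2]{JM}.) The Jack functions $P_\lambda$, indexed by the partitions $\lambda$ of $k$, form a basis of the homogeneous polynomial functionals of weight $k$. They are orthogonal both for the law of $\Xi$ and for the law of $\log X$. For $k\le n$,
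\[
\frac{\E|P_\lambda(\log X)|^2}{\E|P_\lambda(\Xi)|^2}=\mathcal N_\lambda(n):=\prod_{(i,j)\in\lambda}\Big(1+\frac{1-\alpha}{n+j\alpha-i}\Big).
\]
For $\lambda=(1^k)$ one can take $P_\lambda(f)$ to be the coefficient of $z^k$ in $e^f$. As $n\to\infty$, the $s_k(\log X)$ converge jointly to the $s_k(\Xi)$, in law and in moments.

\smallskip
\noindent\textbf{(F2)} (\cite[Chapters 1 and 6]{Sim}.) Given $b_0,b_1,\ldots\in\D$, define
\[
\Phi_0=\Phi_0^*=1,\qquad \Phi_{j+1}=z\Phi_j-\bar b_j\Phi_j^*,\qquad \Phi^*_{j+1}=\Phi_j^*-b_jz\Phi_j.
\]
The possible $\Phi_k^*$ are exactly the polynomials of degree at most $k$ that equal $1$ at $0$ and have no zero in $\overline\D$. We have $|\Phi_k|\le|\Phi_k^*|$ in $\D$. The strong Szeg\H{o} theorem gives
\begin{equation}\label{sumrule}
\|\log\Phi_k^*\|^2=-\sum_{j<k}(j+1)\log(1-|b_j|^2).
\end{equation}

\noindent\textbf{(F3)} (\cite[Chapters 1 and 3]{Sim}.) The measures $\sum_j\mu_j\delta_{w_j}$ correspond bijectively to the sequences of Verblunsky coefficients $(a_0,\dots,a_{n-1})\in\D^{n-1}\times\T$, through
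\[
\frac YX=\frac1{1-z\sigma_0},\qquad
\sigma_k=\frac{a_k+z\sigma_{k+1}}{1+\bar a_kz\sigma_{k+1}},\qquad \sigma_{n-1}=a_{n-1}.
\]
The $n\times n$ Toeplitz determinant of the measure is
\[
\prod_j\mu_j\prod_{j\ne k}|w_j-w_k|=\prod_{k=0}^{n-2}(1-|a_k|^2)^{n-1-k}.
\]

\noindent\textbf{(F4)} (\cite[Proposition 4.2]{KN}.) For our random points and weights the $a_k$ are independent. The last one is uniform on $\T$. For $k\le n-2$, $a_k$ has density proportional to $(1-|a|^2)^{\beta(n-1-k)/2-1}$ on $\D$.

\smallskip
Put $\eta=a_{n-1}$ and $b_j=-\eta\bar a_{n-2-j}$ for $0\le j\le n-2$. Induction gives $\sigma_{n-1-j}=\eta\Phi_j/\Phi_j^*$, so $Y/X=\Phi_{n-1}^*/(\Phi^*_{n-1}-\eta z\Phi_{n-1})$. Since $Y/X$ has $n$ distinct poles,
\begin{equation}\label{factor}
Y=\Phi^*_{n-1},\qquad X=Y\cdot\Big(1-\eta\,\frac{z\Phi_{n-1}}{\Phi_{n-1}^*}\Big).
\end{equation}
By \eqref{sumrule} and (F3), we also have
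\begin{equation}\label{disc}
\sum_{j\ne k}\log|w_j-w_k|=-\|\log Y\|^2-\sum_j\log\mu_j .
\end{equation}
Finally, the weights have means $1/n$ and covariances $(n\delta_{jk}-1)/(n^2(1+n\beta/2))$. Hence, for any complex numbers $y_j$,
\begin{equation}\label{variance}
\E_\mu\Big|\sum_j\Big(\mu_j-\frac1n\Big)y_j\Big|^2\le\frac\alpha{n^2}\sum_j|y_j|^2.
\end{equation}

\begin{lem}\label{domination}
For all $t>0$ and $\varepsilon\ge0$, with $g=\log Y$,
\[
\E\,e^{S(g_t)+\varepsilon N(g)^2}\le\E\,e^{S(\Xi_t)+\varepsilon N(\Xi)^2}.
\]
\end{lem}

\begin{proof}
By (F4), $b_0,\dots,b_{n-2},\eta$ are independent and rotation invariant, and the law of $b_j$ does not depend on $n$. We may therefore realize \eqref{factor} for all $n$ with one sequence $(b_j)_{j\ge0}$ and one $\eta$.

Let $P$ be a polynomial functional. We have $\log\Phi_{j+1}^*=\log\Phi_j^*+\log(1-b_jz\Phi_j/\Phi_j^*)$. So, given $b_0,\dots,b_{j-1}$, the value $P(\log\Phi^*_{j+1})$ is a polynomial in $b_j$ with constant term $P(\log\Phi_j^*)$. Thus $P(\log\Phi_j^*)$ is a martingale. In the same way $P(\log Y)$ is the average of $P(\log X)$ over $\eta$. By (F1) the martingale is bounded in $L^2$, so it converges almost surely and in $L^2$.

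The $k$th Taylor coefficient of $Y/X$ is $\sum_j\mu_j\bar w_j^k$. For $k\ge1$ it tends to zero in $L^2$ as $n\to\infty$, by \eqref{variance} and (F1). Hence $s_k(\log Y)-s_k(\log X)\to0$ in probability. The limits of the $s_k(\log\Phi_j^*)$ are therefore the coefficients of a copy of $\Xi$, as in \cite{CN}.

Now fix $n$, and let $\mathcal F$ be generated by $b_0,\dots,b_{n-2}$. We have shown that $P(g)=\E[P(\Xi)\mid\mathcal F]$ for every $P$. The series for $S(\Xi_t)$ and $\Xi'(z)$ converge absolutely in $L^1$. It follows that $S(g_t)=\E[S(\Xi_t)\mid\mathcal F]$ and $N(g)^2\le\E[N(\Xi)^2\mid\mathcal F]$. Jensen's inequality completes the proof.
\end{proof}

\subsection{Expansions at the corners}

We assume A.1 and A.2 from here through Subsection \ref{ss:prooffekete}. By reflection, $\psi$ continues analytically across each arc of $\T\setminus\{\omega_1,\dots,\omega_m\}$, with $\psi'\ne0$ on these arcs. By Lehman's theorem \cite[Theorem 1]{Leh} (see also \cite[Section 3.2]{MD}), it continues near $\omega_p$ to every sector with that vertex. In each such sector,
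\begin{equation}\label{lehman}
\psi(w)=z_p+A_p(w-\omega_p)^{\gamma_p}\big(1+O(|w-\omega_p|^{\epsilon})\big),\qquad A_p\ne0,
\end{equation}
for some $\epsilon>0$. By Cauchy's estimates this relation may be differentiated. In particular,
\begin{equation}\label{preschw}
\frac{\psi''(w)}{\psi'(w)}=\frac{\gamma_p-1}{w-\omega_p}+O(|w-\omega_p|^{\epsilon-1}).
\end{equation}
Put $U_c=\overline\C\setminus\Gamma_c$.

\begin{lem}\label{kernel}
There is $c\in(0,1/8)$ such that $\psi$ has a one-to-one continuation to $U_{2c}$, and the following holds. Let $u,v\in U_c\setminus\{\omega_1,\dots,\omega_m\}$ with $|u|,|v|\le2$. Put $x=d(u)$, $y=d(v)$ and $D=x+y+|u-v|$. Then
\begin{equation}\label{kernelbound}
|\cL(u,v)|\le\frac C{xy}\Big(\frac{xy}{D^2}\Big)^{\rho}.
\end{equation}
\end{lem}

\begin{proof}
Choose $\vartheta>0$ with $(\pi+4\vartheta)\max(1,\gamma_p)<2\pi$ for all $p$. Consider the sector $|\arg(w/\omega_p-1)|<\pi/2+\vartheta$, cut off at a small radius. On it $\Psi=((\psi-z_p)/A_p)^{1/\gamma_p}$ has derivative close to $1$. Any two points of the sector are joined in it by a path of length comparable to their distance. Hence $\Psi$ is bi-Lipschitz there.

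The values of $\Psi$ lie in a sector of opening $\pi+4\vartheta$ with vertex $0$. In that sector $|a^{\gamma_p}-b^{\gamma_p}|\asymp|a-b|(|a|+|b|)^{\gamma_p-1}$, by homogeneity and compactness. So, in the first sector,
\begin{equation}\label{quotient}
|\psi(u)-\psi(v)|\asymp|u-v|\,(x+y)^{\gamma_p-1}.
\end{equation}

For small $c$, it follows that $\psi$ is continuous and locally one-to-one on $U_{2c}$, the points $\omega_p$ included. It is one-to-one on $|w|\ge1$. By compactness it is one-to-one on $U_{2c}$ once $c$ is small enough.

On bounded parts of $U_{2c}$ we now have
\[
\left|\frac{\psi'(u)\psi'(v)(u-v)^2}{(\psi(u)-\psi(v))^2}\right|\le C\Big(\frac{xy}{D^2}\Big)^{\rho-1}.
\]
Indeed, if $u$ and $v$ are near the same $\omega_p$, then $D\asymp x+y$ and \eqref{quotient} applies. Otherwise $D\asymp1$, the difference quotient of $\psi$ is bounded below, and $|\psi'|\le Cd^{\rho-1}$.

Fix $c'\in(0,1/2)$ so small that the disk $|v-u|\le c'x$ lies in the interior of $U_{2c}$ for all $u$ as in the statement. If $|v-u|\ge c'x$, then $D\asymp|u-v|$, and the last inequality gives \eqref{kernelbound}. Inside the disk, \eqref{kernelbound} follows from the maximum principle for the analytic function $\cL(u,\cdot)$.
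\end{proof}

In particular, $K$ and $\cL$ are analytic when both variables lie in the interior of $U_{2c}$.

We record three properties of $N$. Let $z\in\overline{\Gamma_c}\cap\D$ and $x=1-|z|$. The disk of radius $x/10$ about $z$ lies in $\Gamma_{c/2}$, so the mean value property gives
\begin{equation}\label{pointwise}
x|f'(z)|+x^2|f''(z)|\le CN(f)V(x)^\kappa,\qquad f\in\cA.
\end{equation}
The circle $|z|=1-x$ meets $\Gamma_{c/2}$ in a set of length $O(x)$, and $\int_0^\infty V(x)^{-2\kappa}dx/x=1/\kappa$. Since $\E|\Xi'(z)|^2=\alpha(1-|z|^2)^{-2}$, we get
\begin{equation}\label{bloch}
N(f)\le C\sup_\D\,(1-|z|)|f'(z)|,\qquad \E N(\Xi)^2\le C.
\end{equation}
Lastly, $N(f)\le\sqrt\pi\,\|f\|$.

\subsection{Auxiliary lemmas}

Let $\Sigma=\partial\Gamma_c$. Choose one point $\xi_p$ on each of the $m$ open arcs of $\Sigma\setminus\{\omega_1,\dots,\omega_m\}$. Let $\Sigma'$ be the union of $\Sigma$ and the segments $[0,\xi_p]$, and put
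\[
R(h)=\int_{\Sigma'}|h'(z)|\,V(1-|z|)^\kappa\,|dz|.
\]
On $\Sigma'$ we have $1-|z|\asymp d(z)$. Near $\omega_p$, both are comparable to arc length measured from $\omega_p$. The first lemma carries out the deformation of the contour.

\begin{lem}\label{contour}
Let $g,h\in\cA$, with $h$ analytic on $\overline\D$, and let $t>0$. Then
\[
|\ell(h)|\le CR(h),\qquad |q(h,g_t)|\le CR(h)N(g).
\]
\end{lem}

\begin{proof}
We first show that if $F$ is analytic on $U_c\setminus\{\omega_1,\dots,\omega_m\}$, then
\begin{equation}\label{pairing}
|F'(u)|\le\frac{V(d(u))^\kappa}{d(u)}\ \text{ for }|u|\le2
\quad\Longrightarrow\quad\Big|\oint Fh'\,du\Big|\le CR(h).
\end{equation}
For fixed $n$ we have $F=O(d^{-\kappa})$, so the circle of integration can be deformed to $\Sigma$. We may assume $F(\xi_1)=0$.

The points $\xi_p$ cut $\Sigma$ into arcs $\Sigma_p\ni\omega_p$. Put $u_p=(1+1/n)\omega_p$. Integrate $F'$ along $\Sigma_p$ and along the part of the circle $|u-\omega_p|=1/n$ that lies in $U_c$. This gives $|F(u)-F(u_p)|\le CV(d(u))^\kappa$ on $\Sigma_p$. Taking $u$ to be the endpoints of the successive arcs, we find $|F(u_p)|\le Cn^\kappa$. Therefore
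\[
\Big|\int_{\Sigma_p}Fh'\,du\Big|\le CR(h)+Cn^\kappa\max_j|h(\xi_j)|\le CR(h),
\]
because $h(0)=0$ and $V\asymp n$ on the segments $[0,\xi_j]$. This proves \eqref{pairing}. By \eqref{preschw}, it applies to a constant multiple of $\log\psi'$ and gives the bound for $\ell$.

Integration by parts gives $q(h,g_t)=\frac1{2\pi i}\oint Fh'\,du$, where $F(u)=\frac1{2\pi i}\oint K(u,v)g_t'(v)\,dv$. For fixed $u$, $\cL(u,v)=O(d(v)^{\rho-1})$ near the $\omega_p$, and $\oint\cL(u,v)\,dv=0$. So, for any point $u^*\in\D$,
\[
F'(u)=-\frac1{2\pi i}\oint_\Sigma\cL(u,v)\big(g_t(v)-g_t(u^*)\big)\,dv.
\]
This formula continues $F$ to the interior of $U_{2c}$.

Let $u,x,y,D$ be as in Lemma \ref{kernel}, with $v\in\Sigma$. Take $u^*=(1-x/4)\omega_p$, where $\omega_p$ is nearest to $u$. Join $u^*$ to $v$ in $\overline{\Gamma_c}$ by two radial segments and a circular arc, possibly degenerate, of length $O(D)$ on which $1-|z|\asymp D$. The function $V(r)^\kappa/r$ is decreasing, so the bound \eqref{pointwise} for $g'$ also holds for $g_t'$. Moreover $V(r)\le V(x)\max(r/x,x/r)$. Integrating along the path, we obtain
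\[
|g_t(v)-g_t(u^*)|\le CN(g)V(x)^\kappa\Big(\frac D{\min(x,y)}\Big)^\kappa\le CN(g)V(x)^\kappa\Big(\frac{D^2}{xy}\Big)^\kappa.
\]
By \eqref{kernelbound} and $D\ge x+y$,
\[
|F'(u)|\le CN(g)\frac{V(x)^\kappa}x\int_0^\infty\Big(\frac{xy}{(x+y)^2}\Big)^{\rho-\kappa}\frac{dy}y\le CN(g)\frac{V(x)^\kappa}x .
\]
Now apply \eqref{pairing}.
\end{proof}

The next lemma is a localized inequality of Remez type. It will remove the charges that lie very close to a corner. For $\zeta\in L$ put $\sigma(\zeta)=(1+nd(\phi(\zeta)))^{-2}$, and let $E=\{\zeta\in L:d(\phi(\zeta))<\delta/n\}$.

\begin{lem}\label{remez}
There is $\delta\in(0,1)$ such that, for large $n$, every polynomial $P$ of degree at most $n$ satisfies
\[
\int_L|P|^\beta|d\zeta|\le\int_{L\setminus E}|P|^\beta(1+\sigma)|d\zeta|,\qquad
\max_L|P|^2\le\max_{L\setminus E}|P|^2(1+\sigma).
\]
\end{lem}

\begin{proof}
Fix $p$, and put $a=n^{-\gamma_p}$ and $I=\int_L|P|^\beta\sigma|d\zeta|$. Take $z^+\in\Omega$ and $z^-\in G$ on the bisector of the corner, at distance $3a$ from $z_p$. For $\zeta\in L$, \eqref{lehman} gives
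\[
|\zeta-z^\pm|\asymp a+|\zeta-z_p|\asymp a\,(1+n|\phi(\zeta)-\omega_p|)^{\gamma_p}.
\]
The functions
\[
\Lambda_+(z)=|P(z)|^\beta\Big|\frac a{z-z^+}\Big|^{2/\gamma_p}\ \text{ in }G,\qquad
\Lambda_-(z)=\Big|\frac{P(z)}{\phi(z)^n}\Big|^\beta\Big|\frac a{z-z^-}\Big|^{2/\gamma_p}\ \text{ in }\Omega
\]
are bounded, have subharmonic logarithms, and satisfy $\int_L\Lambda_\pm|d\zeta|\le CI$.

Let $\psi_+$ map $\D$ conformally onto $G$, and let $\psi_-=\psi$. Since $L$ is rectifiable, the subharmonic function $(\Lambda_\pm\circ\psi_\pm)|\psi_\pm'|$ is majorized by the Poisson integral of its boundary values. With Koebe's distortion theorem this yields $\Lambda_\pm(z)\le CI/\dist(z,L)$ for bounded $z$. In the part of $\Omega$ where $|z-z_p|\le2a$ we have $|\phi|^n\le C$. Hence
\[
|P(z)|^\beta\le CI/\dist(z,L),\qquad |z-z_p|\le2a.
\]
The mean of $\log(a/\dist(z,L))$ over a disk of radius $a$ is bounded above. Since $\log|P|$ is subharmonic, $|P|^\beta\le CI/a$ for $|z-z_p|\le a$.

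The component of $E$ that contains $z_p$ has length at most $C\delta^{\gamma_p}a$. For small $\delta$ we therefore get
\[
\int_E|P|^\beta|d\zeta|\le\frac I2\le\frac12\int_E|P|^\beta|d\zeta|+\frac12\int_{L\setminus E}|P|^\beta\sigma|d\zeta|.
\]
This gives the first inequality.

For the second, suppose that $\max_L|P|=1$ is attained on that component of $E$. Since $|P|\le|\phi|^n$ in $\Omega$, we have $|P|\le C$ for $|z-z_p|\le2a$. Hence $|P'|\le C/a$ for $|z-z_p|\le a$. For small $\delta$, an endpoint of the component satisfies $|P|\ge9/10$ and $\sigma\ge1/4$, and so $|P|^2(1+\sigma)>1$.
\end{proof}

We turn to the Gaussian side. Regard $\{f\in\cA:\|f\|<\infty\}$ as a real Hilbert space, and write $\re q(f_t,f_t)=\langle T_tf,f\rangle$ with $T_t$ symmetric. The operator $T_t$ is of trace class. Its eigenvalues are plus and minus the singular values of the Grunsky matrix $B_t=(\sqrt{kl}\,a_{kl}e^{-(k+l)t})$ of $L_t$. Since $L$ is a quasicircle, the strict Grunsky inequality \cite[Section 9.4]{PomBook} gives $\|T_t\|\le k_0<1$, uniformly in $t$. By \cite{TT,Wang} (see \cite[Section 1]{JV}),
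\begin{equation}\label{det}
\log\det(I-T_t)=\log\det(I-B_tB_t^*)=-\tfrac1{12}I^L(L_t).
\end{equation}
The functional
\[
J_t(f)=\re\big[q(f_t,f_t)-\ell(f_t)\big]-\|f\|^2
\]
has a unique maximizer $f^*$, which depends on $t$, and
\begin{equation}\label{concave}
(1-k_0)\|f-f^*\|^2\le J_t(f^*)-J_t(f)\le2\|f-f^*\|^2.
\end{equation}
We compare $f^*$ with
\[
f^0(z)=\sum_pc_p\log(1-e^{-t}z/\omega_p),\qquad c_p=\frac{\gamma_p-1}{2\gamma_p}.
\]
The leading terms of the two energies below were found in \cite{JV} from the Grunsky coefficients. We need bounded errors, so we compute them directly.

\begin{lem}\label{energy}
As $t\to0$,
\[
I^L(L_t)=2\sum_p\frac{(1-\gamma_p)^2}{2-\gamma_p}\log\frac1t+O(1),\qquad
I^F(L_t)=8\chi_*\log\frac1t+O(1),
\]
\[
J_t(f^*)=\chi_*\log\frac1t+O(1),\qquad \|f^*-f^0\|\le C,\qquad N(f^*)\le C.
\]
\end{lem}

\begin{proof}
\emph{The exterior.} By \eqref{preschw},
\begin{equation}\label{exterior}
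\cD_{\Omega_t}(\log|\phi'|)=\frac1\pi\int_{|w|>e^t}\Big|\frac{\psi''}{\psi'}\Big|^2dA=\sum_p(1-\gamma_p)^2\log\frac1t+O(1).
\end{equation}

\emph{Two test functions.} In $\Omega$ put $v_1=\log|\phi'|$ and $v_2=\arg(z\phi'/\phi)$, with $v_2(\infty)=0$. Near a corner write $z=z_p+re^{i\theta}$ and $\gamma=\gamma_p$. By \eqref{lehman} and \eqref{preschw}, after decreasing $\epsilon$,
\begin{equation}\label{model}
\nabla\big(v_1+iv_2-(\gamma^{-1}-1)\log(z-z_p)\big)=O(r^{\epsilon-1}).
\end{equation}
For $r$ less than a small $r_0$, the domain $G$ is given by $\theta_1(r)<\theta<\theta_2(r)$. Here $\theta_1,\theta_2$ are Lipschitz and $\theta_2-\theta_1=(2-\gamma)\pi+O(r)$. Extend $v_1$ and $v_2$ to this part of $G$ by linear interpolation in $\theta$, and to the rest of $G$ as Lipschitz functions. By \eqref{model}, in $G$ near $z_p$,
\[
r^2|\nabla v_1|^2=\frac{(1-\gamma)^2}{\gamma^2}+O(r^\epsilon),\qquad
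r^2|\nabla v_2|^2=\frac{(1-\gamma)^2}{(2-\gamma)^2}+O(r^\epsilon).
\]
For small $c'$ the disk $r<c't^\gamma$ lies in $G_t$. Redefine $v_1,v_2$ in each such disk so that they are continuous with gradient $O(t^{-\gamma})$. The disks contribute $O(1)$ to the Dirichlet integrals. So does the rest of $G_t\setminus G$: by conformal invariance, its contribution is at most $C\int_{1<|w|<e^t}(t+d(w))^{-2}dA$. Hence
\begin{equation}\label{tests}
\begin{aligned}
\cD_{G_t}(v_1)&=\sum_p(1-\gamma_p)^2\frac{2-\gamma_p}{\gamma_p}\log\frac1t+O(1),\\
\cD_{G_t}(v_2)&=\sum_p(1-\gamma_p)^2\frac{\gamma_p}{2-\gamma_p}\log\frac1t+O(1).
\end{aligned}
\end{equation}

\emph{The Loewner energy.} A suitable branch $v$ of $\arg(z\varphi_t'/\varphi_t)$ is harmonic in $G_t$ and equals $v_2$ on $L_t$. Indeed, on $L_t$ both give the angle from the outer normal to $z$. Write $\log|\varphi_t'|=\log|z\varphi_t'/\varphi_t|+\log|\varphi_t/z|$. Green's formula and the Cauchy--Riemann equations give
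\[
\cD_{G_t}(\log|\varphi_t'|)-\cD_{G_t}(v)=-\frac1\pi\int_{L_t}\log|z|\;d\big(2v_2+\arg\varphi_t-\arg z\big)=O(1).
\]
For the last step, note that $\log|z|$ and $v_2$ are uniformly bounded on $L_t$, while $\log|z|$, $\arg z$ and $\arg\varphi_t$ have uniformly bounded variation. The term with $v_2$ is integrated by parts.

By Dirichlet's principle, $\cD_{G_t}(v)\le\cD_{G_t}(v_2)$. For the reverse bound, let $C_1t^\gamma<r<r_0$ with $C_1$ large, and put $e(r)=r^\epsilon+tr^{-1/\gamma}$. By \eqref{lehman}, a point of the circle $|z-z_p|=r$ lies in $\Omega_t$ if its angular distance from $G$ exceeds $Ce(r)$. So the circle contains an arc of $G_t$ with endpoints on $L_t$ and opening $(2-\gamma)\pi+O(e(r))$. By \eqref{model}, the values of $v$ at the endpoints differ by $\pi|1-\gamma|+O(e(r))$. The Cauchy--Schwarz inequality on this arc gives
\[
\frac1\pi\int|\partial_\theta v|^2d\theta\ge\frac{(1-\gamma)^2}{2-\gamma}-Ce(r).
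\]
Integrating against $dr/r$ and summing over the corners, we get $\cD_{G_t}(v)\ge\cD_{G_t}(v_2)-C$. With \eqref{exterior} and \eqref{tests}, this proves the formula for $I^L$.

\emph{The remaining assertions.} Dirichlet's principle, \eqref{exterior} and \eqref{tests} give $I^F(L_t)\le8\chi_*\log(1/t)+C$.

Let $f\in\cA$ be a polynomial. Take the real measure on $\T$ of total mass zero for which the integral of $w^{-k}$ is $s_k(f)$, $k\ge1$. Let $\nu$ be its image under $w\mapsto\psi(e^tw)$, and let $U(z)=-\int\log|z-\zeta|\,d\nu(\zeta)$. Let $\tilde v$ equal $\log|\phi'|$ on $\overline{\Omega_t}$ and be harmonic in $G_t$. The definition of $K$ and Green's formula give
\[
\|f\|^2-\re q(f_t,f_t)=\int U\,d\nu=\tfrac12\cD_\C(U),\qquad
-\re\ell(f_t)=\int\tilde v\,d\nu=\tfrac12\cD_\C(\tilde v,U).
\]
Hence $J_t(f)\le\frac18\cD_\C(\tilde v)=\frac18I^F(L_t)$. By density, this also holds for $f^*$.

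On the other hand, \eqref{charges} and \eqref{lehman} give
\[
J_t(f^0)=\sum_p\big[(1-\gamma_p)c_p^2-(1-\gamma_p)c_p-c_p^2\big]\log\frac1t+O(1)=\chi_*\log\frac1t+O(1),
\]
since the terms that involve two different corners are bounded. Thus $J_t(f^0)$, $J_t(f^*)$ and $\frac18I^F(L_t)$ all equal $\chi_*\log(1/t)+O(1)$. Then \eqref{concave} bounds $\|f^*-f^0\|$. Finally $N(f^*)\le N(f^0)+\sqrt\pi\|f^*-f^0\|\le C$, by \eqref{bloch}.
\end{proof}

\begin{lem}\label{gauss}
Put $W(t)=\E\,e^{S(\Xi_t)}$. Then $W(t)\asymp t^{-\chi_\beta}$. There is $\varepsilon_0>0$, independent of $n$ and $t$, such that
\[
\E\,e^{S(\Xi_t)+\varepsilon_0N(\Xi)^2}\le CW(t).
\]
\end{lem}

\begin{proof}
In an orthonormal basis of our real Hilbert space, the coordinates of $\Xi$ are independent with density proportional to $e^{-\beta x^2/2}$. The functional $S(f_t)-\frac\beta2\|f\|^2$ attains its maximum $\frac\beta2(1-\alpha)^2J_t(f^*)$ at $(1-\alpha)f^*$. Diagonalizing $T_t$ and completing the square, we obtain
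\[
\log W(t)=-\frac12\log\det(I-T_t)+\frac{(\beta-2)^2}{2\beta}J_t(f^*).
\]
The first assertion follows from \eqref{det} and Lemma \ref{energy}.

Weight the law of $\Xi$ by $e^{S(\Xi_t)}/W(t)$. The same calculation shows that then $\Xi=(1-\alpha)f^*+\Xi^\circ$, where $\Xi^\circ$ is a centered Gaussian whose covariance is at most $(1-k_0)^{-1}$ times the original one. By \eqref{bloch}, $N(\Xi^\circ)^2$ has mean at most some constant $C_0$. It is a sum of squares of independent centered real Gaussians. So the mean of $e^{2\varepsilon_0N(\Xi^\circ)^2}$ is at most $(1-4\varepsilon_0C_0)^{-1/2}$. Take $\varepsilon_0=1/(8C_0)$ and use $N(f^*)\le C$.
\end{proof}

\subsection{Proofs of Theorems \ref{compare} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{compare}]
In this proof $C$ may depend on $\delta$, but not on $\tau$. Put
\[
Q=Y/X,\qquad h=f-g=-\log Q,\qquad M=1+N(f),\qquad x=1-|z|.
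\]
Since $\re Q>1/2$ in $\D$, the Schwarz lemma gives
\begin{equation}\label{hprime}
|h'(z)|\le2\min\big(x^{-1},|Q'(z)|\big).
\end{equation}
By \eqref{bloch}, $|N(f)-N(g)|\le C$ for every choice of the weights.

For $t'>0$ we have $q(f_{t'},f_{t'})-q(g_t,g_t)=q(f_{t'}-g_t,f_{t'})+q(f_{t'}-g_t,g_t)$. Apply Lemma \ref{contour} and let $t'\to0$. This is allowed because no $w_j$ lies in $\overline{\Gamma_c}$. We obtain
\begin{equation}\label{split}
|q(f,f)-q(g_t,g_t)|+|\ell(f)-\ell(g_t)|\le CM\big(R(f-f_t)+R(h_t)\big).
\end{equation}

For $z\in\overline{\Gamma_c}$ with $x\ge1/n$, \eqref{pointwise} gives
\begin{equation}\label{poisson}
\sum_j\frac1{|w_j-z|^2}=\frac{n-2\re(zf'(z))}{1-|z|^2}\le\frac{CMn}x.
\end{equation}
Taking $z=(1-1/n)\omega_p$ and summing over $p$, we find
\begin{equation}\label{sigmasum}
\sum_j(1+nd(w_j))^{-2}\le CM.
\end{equation}

\emph{Estimate of $R(f-f_t)$.} Let $z\in\overline{\Gamma_c}$ with $x\le1/n$. Then $z$ is within $C/n$ of some $\omega_p$. Also $|z-w_j|\ge\max(x,\delta/n-Cx)\ge1/(Cn)$. Hence $|w_j-(1-1/n)\omega_p|\le C|w_j-z|$, and \eqref{poisson} yields
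\[
|f''(z)|\le\sum_j|w_j-z|^{-2}\le CMn^2.
\]
Radial integration from $x=1/n$ gives $|f'(z)|\le CMn$. Using \eqref{pointwise} for $x\ge1/n$, we conclude that
\[
|(zf')'|\le CMn^2(1+nx)^{\kappa-2}\quad\text{on }\overline{\Gamma_c}.
\]
Now $(f-f_t)'(z)=\int_0^te^{-r}(zf')'(e^{-r}z)\,dr$, and $\Gamma_c$ is starlike. Since $\kappa\le1/4$,
\begin{equation}\label{first}
R(f-f_t)\le CMtn^2\int_0^1(1+nx)^{\kappa-2}V(x)^\kappa dx\le C\tau M.
\end{equation}

\emph{Estimate of $R(h_t)$.} Let $z\in\overline{\Gamma_c}$ with $x\ge1/n$. We have $\E_\mu Q=1-zf'/n$, so \eqref{pointwise} gives $x|\E_\mu Q'|\le CM(nx)^{\kappa-1}$. By \eqref{variance} and \eqref{poisson},
\[
x^2\,\E_\mu|Q'-\E_\mu Q'|^2\le\frac{\alpha x^2}{n^2}\sum_j|w_j-z|^{-4}\le\frac{CM}{nx}.
\]
For equal weights the left side is zero. From \eqref{hprime} and $\min(1,y)\le\sqrt y$ we get
\[
\E_\mu|h'(z)|\le CM^{1/2}x^{-1}(nx)^{(\kappa-1)/2}.
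\]
The right side decreases with $x$, so it also bounds $\E_\mu|h_t'(z)|$. For $x\le1/n$, \eqref{hprime} gives $|h_t'|\le4/t$. Therefore
\begin{equation}\label{second}
\E_\mu R(h_t)\le\frac Ct\int_0^{1/n}(nx)^{-\kappa}dx+CM^{1/2}\int_{1/n}^1(nx)^{(3\kappa-1)/2}\frac{dx}x\le\frac C\tau+CM^{1/2}.
\end{equation}

By \eqref{split}, \eqref{sigmasum}, \eqref{first} and \eqref{second}, the left side in the theorem is at most $C\tau M^2+C\tau^{-1}M^{3/2}$. Choose $\tau$ with $C\tau\le\varepsilon/4$. The bound is then at most $\frac\varepsilon2M^2$ plus a constant, and $M^2\le2N(g)^2+C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
\emph{Upper bound.} Apply the first inequality of Lemma \ref{remez} to each variable of $Z_n(L)$ in turn. As in \eqref{rep}, this gives
\[
\cZ_n\le\E\Big[\mathbf 1_{\{\min_jd(w_j)\ge\delta/n\}}\exp\Big(S(\log X)+\sum_j(1+nd(w_j))^{-2}\Big)\Big].
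\]
Apply Theorem \ref{compare} with $\varepsilon\le\varepsilon_0/(1+\beta)$. The exponent is then at most $\E_\mu[S(g_t)+\varepsilon_0N(g)^2]+C$, where $g=\log Y$ and $t=\tau/n$. By Jensen's inequality and Lemmas \ref{domination} and \ref{gauss},
\[
\cZ_n\le C\,\E\,e^{S(g_t)+\varepsilon_0N(g)^2}\le CW(\tau/n)\le Cn^{\chi_\beta}.
\]

\emph{Lower bound.} Put $H(f)=\exp\big(\frac\beta4q(f,f)+\frac12(1-\frac\beta2)\ell(f)\big)$, so that $|H|^2=e^S$. For $f\in\cA$ and $\zeta\in\D$,
\[
H\big(f(\zeta\,\cdot)\big)=\sum_{k\ge0}H_k(f)\zeta^k,
\]
where $H_k$ is a homogeneous polynomial functional of weight $k$. Put $h_k=\E|H_k(\Xi)|^2$. Rotation invariance and Parseval's identity give $W(t)=\sum_kh_ke^{-2kt}$.

For $f=\log X$, the series is a bounded analytic function of $\zeta$ multiplied by $\prod_j\psi'(w_j/\zeta)^{1/2}$, by \eqref{charges}. Since $L$ is rectifiable, it lies in the Hardy space of exponent $2/n$. By Smirnov's theorem, $\sum_k|H_k(f)|^2$ is at most the mean square of its boundary values. Rotation invariance and \eqref{rep} now give
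\begin{equation}\label{parseval}
\cZ_n\ge\sum_{k\ge0}\E|H_k(\log X)|^2.
\end{equation}
This holds for every rectifiable $L$.

For a partition of $k\le n/2$, each factor of $\mathcal N_\lambda(n)$ is at least $1-2|1-\alpha|/n$. So (F1) yields $\cZ_n\ge C^{-1}\sum_{k\le n/2}h_k$. For any $t>0$,
\[
\sum_{k\le n/2}h_k\ge W(2t)-\sum_{k>n/2}h_ke^{-4kt}\ge W(2t)-e^{-nt}W(t).
\]
Take $t=A/n$ with $A$ a large constant. By Lemma \ref{gauss}, the right side is at least $\frac12W(2t)\ge C^{-1}n^{\chi_\beta}$. This proves the theorem. The corollary follows from it and Lemma \ref{energy}.
\end{proof}

\subsection{Proof of Theorem \ref{fekete}}\label{ss:prooffekete}

\emph{Upper bound.} Apply the second inequality of Lemma \ref{remez} to each variable in turn. We obtain distinct points $w_j$ with $d(w_j)\ge\delta/n$ such that, with $f=\log X$,
\[
\log\Delta_n(L)\le\sum_{j\ne k}\log|w_j-w_k|+\re[q(f,f)-\ell(f)]+\sum_j(1+nd(w_j))^{-2}.
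\]
Take $\mu_j=1/n$ and $g=\log Y$. By \eqref{disc} and Theorem \ref{compare}, with $t=\tau/n$,
\[
\log\Delta_n(L)\le n\log n+J_t(g)+\varepsilon N(g)^2+C.
\]
By Lemma \ref{energy}, $N(g)^2\le2\pi\|g-f^*\|^2+C$. Choose $\varepsilon=(1-k_0)/(2\pi)$. Then \eqref{concave} gives
\[
J_t(g)+\varepsilon N(g)^2\le J_t(f^*)+C\le\chi_*\log n+C.
\]

\emph{Lower bound.} Let $Y$ be any polynomial of degree less than $n$, with $Y(0)=1$ and no zero in $\overline\D$. We claim that
\begin{equation}\label{lowerfek}
\log\Delta_n(L)\ge n\log n+J_t(\log Y),\qquad t>0.
\end{equation}
By (F2) and (F3), each $\eta\in\T$ determines points $w_j$ and weights $\mu_j$ for which \eqref{factor} holds with this $Y$. Put $f=\log X$. Apply the maximum principle to $\re\sum_{j\ne k}K(\zeta w_j,\zeta w_k)$ in $|\zeta|>1$, and evaluate at $\zeta=e^t$. This gives
\[
\log\Delta_n(L)\ge\sum_{j\ne k}\log|w_j-w_k|+\re[q(f_t,f_t)-\ell(f_t)].
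\]
The sum is at least $n\log n-\|\log Y\|^2$, by \eqref{disc} and $\prod_j\mu_j\le n^{-n}$. By \eqref{factor}, the bracket extends analytically to $|\eta|\le1$. Its mean over $\eta\in\T$ is its value at $\eta=0$, where $f=\log Y$. This proves \eqref{lowerfek}.

Put $k=\lfloor(n-1)/m\rfloor$, $t=1/k$ and $r=e^{-t}$. Fix $p$, and let $a=-c_p>-1/4$. In (F2) take the classical circular Jacobi coefficients $b_j=-a/(j+1+a)$. By \eqref{sumrule},
\[
\|\log\Phi_k^*\|^2=a^2\log k+O(1).
\]
The numbers $x_j=r\Phi_j(r)/\Phi_j^*(r)\in(-1,1)$ satisfy $x_0=r$ and $x_{j+1}=r(x_j-b_j)/(1-b_jx_j)$. For $y_j=(1-x_j)/(1+x_j)$ this implies
\[
y_{j+1}\le\frac{1+b_j}{1-b_j}\,y_j+y_0=\frac{j+1}{j+1+2a}\,y_j+y_0,\qquad y_0\le\frac t2.
\]
By induction, $y_j\le(j+1+2a)t$. Hence $|b_j|(1-x_j)\le Ct$, and
\[
\log\Phi_k^*(r)=\sum_{j<k}\log(1-b_jx_j)=\sum_{j<k}\log(1-b_j)+O(1)=a\log k+O(1).
\]
Since $\langle f,\log(1-rz)\rangle=-\re f(r)$, we obtain
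\[
\|\log\Phi_k^*-c_p\log(1-rz)\|^2=\|\log\Phi_k^*\|^2-2a\log\Phi_k^*(r)-a^2\log(1-r^2)=O(1).
\]

Let $Y$ be the product over $p$ of the polynomials $\Phi_k^*(z/\omega_p)$ so obtained. It has degree less than $n$, and $\|\log Y-f^0\|\le C$. By \eqref{concave} and Lemma \ref{energy}, $J_t(\log Y)\ge\chi_*\log n-C$. Now \eqref{lowerfek} completes the proof. \qed

\subsection{Proof of Theorem \ref{wp}}

The function $\psi'$ is continuous on $|w|\ge1$, satisfies $|\psi'-1|<1/2$, and has no term in $1/w$. Any two points $u,v$ of $|w|\ge1$ are joined there by a path of length at most $\frac\pi2|u-v|$. So a primitive $\psi$ is single-valued and bi-Lipschitz, and $L$ is a $C^1$ quasicircle of capacity one. It is a Weil--Petersson curve because
\[
\int_{|w|>1}|\psi''/\psi'|^2dA=\frac\pi{100}\sum_jj^{-4}<\infty.
\]
Let $n=4^j$. The coefficient of $w^{-n}$ in $\log\psi'$ is $l_n=1/(10j^2\sqrt n)$.

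Let $P(f)$ be the coefficient of $z^n$ in $e^f$. Then $|P(\log X)|=1$. By \eqref{parseval}, the Cauchy--Schwarz inequality and (F1),
\[
\cZ_n^{1/2}\ge\big|\E\,H_n(\log X)\overline{P(\log X)}\big|=\mathcal N_{(1^n)}(n)\,\big|\E\,H_n(\Xi)\overline{P(\Xi)}\big|.
\]
Here $\mathcal N_{(1^n)}(n)=n!\,\Gamma(\alpha)/\Gamma(n+\alpha)\asymp n^{1-\alpha}$.

A monomial $\prod_ks_k^{r_k}$ of weight $n$ has coefficient $\prod_k(-1/k)^{r_k}/r_k!$ in $P$. For the law of $\Xi$ the monomials are orthogonal, with squared norms $\prod_k(\alpha k)^{r_k}r_k!$. So the last expectation is the value of $H_n$ at $s_1=s_2=\dots=-\alpha$, that is, at $f=-\alpha\log(1-z)$. For this $f$, \eqref{charges} gives
\[
H\big(f(\zeta\,\cdot)\big)=\exp\Big(\Big[\frac{\beta\alpha^2}4-\frac\alpha2\Big(1-\frac\beta2\Big)\Big]\log\psi'(1/\zeta)\Big)=\psi'(1/\zeta)^{1/2}.
\]
All coefficients of $\log\psi'$ are nonnegative, so the coefficient of $\zeta^n$ here is at least $l_n/2$. This proves the bound for $\cZ_n$.

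Finally, let $w_1,\dots,w_n$ be the $n$th roots of unity, so that $\prod_{i\ne k}|w_i-w_k|=n^n$. For $|\zeta|>1$,
\[
\Theta(\zeta):=\sum_{i\ne k}K(\zeta w_i,\zeta w_k)=-nl_n\zeta^{-n}+O(\zeta^{-2n}).
\]
By the maximum principle, $\re\Theta\le\log(\Delta_n(L)/n^n)$. Carath\'eodory's coefficient inequality gives $nl_n\le2\log(\Delta_n(L)/n^n)$, which is the second bound. \qed

\end{document}
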